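\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{question}[proposition]{Question}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\T{\mathbb T}\def\P{\mathbf P}
\def\eps{\epsilon}\def\bn{\overline\nabla}\def\bD{\overline\Delta}
\def\HH{\mathcal H}\def\LL{\mathcal L}\def\NN{\mathcal N}
\def\BB{\mathcal B}\def\EE{\mathcal E}\def\CC{\mathcal C}
\def\wt{\widetilde}

\begin{document}
\title[Probabilistic well-posedness for the gravity water waves]
{Probabilistic local well-posedness for the gravity water waves
below the scaling regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study periodic gravity waves on deep water, with Gaussian initial
elevation and vertical velocity of arbitrary size. For a three-dimensional
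fluid, we prove that the smooth solutions with truncated data converge almost
surely, locally in time, when the elevation has Sobolev regularity
$s>\frac74$. This is strictly below the scaling-critical exponent $2$. For a
two-dimensional fluid we obtain $s>\frac{13}8$. We start from the random
averaging ansatz of Bringmann and Deng--Nahmod--Yue, in the form that Sun and
Tzvetkov gave it for weak dispersion: the high frequencies are almost
transported by a flow independent of them, and should be measured in
$L^\infty$. To handle a free boundary, we switch on each dyadic block of the
data along a Brownian path, and we prove an $L^\infty$ bound for the
linearized equation which loses only half of the derivatives of the Sobolev
embedding.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $d\in\{1,2\}$ and $\T=\R/2\pi\mathbb Z$. An incompressible irrotational
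fluid fills $\Omega=\{(x,y)\in\T^d\times\R:\ y<\eta(t,x)\}$ and moves under
unit gravity. Its velocity is $v=\bn\Phi$, where $\bn=(\nabla,\partial_y)$ and
$\Phi$ is bounded and harmonic. The pressure
$p=-(\partial_t\Phi+\frac12|v|^2+y)$ vanishes on the free surface
$\Gamma=\{y=\eta\}$. With $\psi=\Phi|_\Gamma$, the motion is governed by
\begin{equation}\label{WW}
\partial_t\eta=G(\eta)\psi,\qquad
\partial_t\psi+\eta+\frac12|\nabla\psi|^2
-\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}=0,
\end{equation}
where $G(\eta)\psi=(\Phi_y-\nabla\eta\cdot\nabla\Phi)|_\Gamma$ is the
Dirichlet--Neumann operator. We write $(V,B)=v|_\Gamma$ and measure solutions
by $(\eta,B)\in H^s\times H^{s-\frac12}$. On $\R^d$ the equation is invariant
under $\eta\mapsto\lambda^{-1}\eta(\lambda^{1/2}t,\lambda x)$, so the critical
exponent is $s_c=\frac d2+1$.

Well-posedness for large smooth data is due to Wu \cite{Wu1,Wu2}; see also
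Lannes \cite{La1}. Alazard, Burq and Zuily \cite{ABZ1} reached
$s>s_c+\frac12$, and went lower in \cite{ABZ2} with Strichartz estimates. For
$d=2$, Ai \cite{Ai} obtained $s>\frac{23}{10}$. For $d=1$, Ai, Ifrim and Tataru
\cite{AIT} obtained $s\ge\frac74$, and Strichartz estimates are expected to
gain a further $\frac18$ on the line. All these exponents lie above $s_c$, and
no deterministic theory in $H^s$ is expected below $s_c$.

The sea, however, is usually modelled as a Gaussian field. For semilinear
equations, it has been known since Bourgain \cite{Bou} and Burq--Tzvetkov
\cite{BT} that random data may have a good evolution below the critical
regularity. The ansatz of Bringmann \cite{Bri} and Deng--Nahmod--Yue
\cite{DNY} extends this to equations with little or no nonlinear smoothing;
see also \cite{ST,BCST}. For water waves, Deng, Ionescu and Pusateri
\cite{DIP} studied small smooth random data over long times. We know of no
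result for rough random data, for \eqref{WW} or for any other free boundary
Euler equation.

\subsection{Setup and the main result}
Let $(e_j)$ be the real trigonometric orthonormal basis of the functions with
mean zero on $\T^d$, with $-\Delta e_j=\lambda_j^2e_j$. Let $\Pi_n$ be the
projector on $E_n=\mathrm{span}\{e_j:\lambda_j\le n\}$. Given independent
standard real Gaussians $g_j,g_j'$, set
\begin{equation}\label{data}
\eta^\omega=\sum_jc_jg_je_j,\qquad \beta^\omega=\sum_jc_j'g_j'e_j,\qquad
|c_j|+\lambda_j^{-\frac12}|c_j'|\le C_0\lambda_j^{-s-\frac d2}.
\end{equation}
Almost surely $(\eta^\omega,\beta^\omega)\in H^\sigma\times H^{\sigma-\frac12}$
for all $\sigma<s$. If $|c_j|\sim\lambda_j^{-s-d/2}$, then
$\eta^\omega\notin H^s$ almost surely.

We prescribe the vertical velocity rather than $\psi$, because for a Gaussian
$\psi$ the field $V=\nabla\psi-B\nabla\eta$ would be no smoother than
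$\nabla\eta$. Given $(\eta_0,\beta_0)$, the bounded harmonic extension
$\HH\beta_0$ to $\{y<\eta_0\}$ tends to a constant $\beta_\infty$ as
$y\to-\infty$. We define the initial potential by
\begin{equation}\label{init}
\Phi_y=\HH\beta_0-\beta_\infty,\qquad \int_{\T^d}\psi\,dx=0 .
\end{equation}
Thus $B(0)=\beta_0-\beta_\infty$. The choice $c_j'=\lambda_j^{1/2}c_j$ gives,
at small amplitude, the usual stationary random sea. We denote by
$u_n=(\eta_n,B_n)$ the smooth solution with data
$(\Pi_n\eta^\omega,\Pi_n\beta^\omega)$.

\begin{question}\label{Q}
Is there $s<s_c$ such that, almost surely, the solutions $u_n$ exist on a
common time interval and converge there to a solution of \eqref{WW}?
\end{question}

This is the notion of strong solution used in \cite{ST,BCST}. Our main result
answers Question \ref{Q} positively for three-dimensional fluids.

\begin{theorem}\label{main}
Let $d\in\{1,2\}$, $s>\frac32+\frac d8$ and $1\le\sigma<s$. There is $\eps>0$
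with the following property. Almost surely there exists $T>0$ such that all
the $u_n$ are defined on $[-T,T]$ and converge in
\[
C\big([-T,T];H^\sigma\times H^{\sigma-\frac12}\big)\cap
C\big([-T,T];C^{\frac32+\eps}\times C^{1+\eps}\big).
\]
The limit is a classical solution of \eqref{WW} with data
$(\eta^\omega,\beta^\omega)$.
\end{theorem}

For $d=2$ the condition reads $s>\frac74$, whereas $s_c=2$. No smallness is
assumed. For $d=1$ it reads $s>\frac{13}8$, which is below the exponent of
\cite{AIT} but above $s_c=\frac32$. We do not claim that these exponents are
optimal. The solution is characterized as the limit of the $u_n$, and we do
not discuss uniqueness in a larger class.

\subsection{Difficulties and the strategy}
The system \eqref{WW} is quasilinear, so the solution is not the free
evolution plus a smoother term. The data are as regular in H\"older spaces as
in Sobolev spaces, but this does not help directly, since $e^{it|D|^{1/2}}$
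loses $\frac d4$ derivatives in H\"older spaces.

We follow the guideline of Sun and Tzvetkov \cite{ST} for the weakly dispersive
NLS. There, the high-low interactions are absorbed in a linear flow whose
coefficients are independent of the high-frequency Gaussians. As the
dispersion is weak, this flow is close to a transport, and its output is
estimated in $L^\infty$. We use both parts of this idea.

First, the linearization of \eqref{WW} obeys an $L^2$ estimate which involves
only the norm
\[
\|u\|_\CC:=\|\eta\|_{C^{\frac32+\eps}}+\|B\|_{C^{1+\eps}}
\]
of the background. If it is applied to an independent Gaussian block of
frequency $N$, it therefore produces an elevation of size $N^{-s}$ in
$L^\infty$, with no Sobolev loss.

Second, the block has a nonlinear effect. This effect solves the linearized
equation with a source which, in the equation for the potential, has size
$N^{1-2s}$ in $L^\infty$. Passing from the potential to the elevation costs
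$N^{1/2}$, and Sobolev's inequality would cost $N^{d/2}$ more. For $d=2$ this
would stop us exactly at $s_c$. But a wave of frequency $N$ moves with speed
$N^{-1/2}$ relative to the fluid, so only a ball of that radius contributes to
the value at a point. We show that this reduces $N^{d/2}$ to $N^{d/4}$. The
norm $\|\cdot\|_\CC$ is then controlled if
\[
1-2s+\tfrac12+\tfrac d4<-\tfrac32,
\]
which is the condition of Theorem \ref{main}.

\subsection{The resolution ansatz}
We write the part of the data at frequencies in $(\frac N2,N]$ as
$\sum_j\gamma_jW_j(1)h_j$, with independent Brownian motions $W_j$ and fixed
vectors $h_j$. We replace $W_j(1)$ by $W_j(\tau)$ and apply It\^o's formula to
the solution, as a function of its data:
\begin{equation}\label{ansatz}
u_N-u_{\frac N2}=\sum_j\gamma_j\int_0^1\partial_{h_j}u\;dW_j(\tau)
+\frac12\int_0^1\sum_j\gamma_j^2\,\partial^2_{h_j}u\;d\tau .
\end{equation}
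The first term plays the role of the colored Gaussians of \cite{DNY,ST}, with
the full linearized flow as the random averaging operator. Its coefficients
are adapted, which replaces independence. The identity is exact, so there is
no further remainder. Building a Gaussian field along a Brownian path is a
familiar device in field theory, see \cite{BG}.

\medskip\noindent{\bf Probabilistic local convergence.}
Theorem \ref{main} follows from a quantitative statement. Set
$\|u\|_\sigma=\|u\|_\CC+\|\eta\|_{H^\sigma}+\|B\|_{H^{\sigma-1/2}}$.

\begin{theorem}\label{local}
Under the assumptions of Theorem \ref{main}, there is $\eps>0$ such that for
every $\delta>0$ there are $T>0$, a dyadic $N_0$, and an event of probability
at least $1-\delta$ on which the following holds. For all dyadic $N>N_0$ and
all integers $n\in[\frac N2,N]$, the solution $u_n$ exists on $[0,T]$ and
\begin{equation}\label{incr}
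\sup_{0\le t\le T}\|u_n(t)-u_{\frac N2}(t)\|_\sigma\le N^{-\eps}.
\end{equation}
\end{theorem}

\medskip\noindent{\bf Organization of the article.}
Section 2 collects the elliptic and probabilistic tools. In Section 3 we state
two deterministic propositions and deduce the theorems from them. Section 4
treats the linearized equation. The two propositions are proved in Sections 5
and 6, and a commutator estimate is proved in the appendix.

\section{Notations and preliminaries}

\subsection{General notations}
We fix a small $\eps>0$ and a bound $K$ for $\|u\|_\CC$. Implicit constants
may depend on $K,\eps,s,C_0$ and on the number of derivatives, but never on
the frequencies or on $T\le1$. We write $A\lessapprox A'$ for
$A\lesssim N^{C\eps}A'$, with $C$ depending only on $s$. We set
$D_t=\partial_t+V\cdot\nabla$ on the surface, $D_t=\partial_t+v\cdot\bn$ in the
fluid, and $\bD=\Delta+\partial_y^2$.

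Let $S_R$ be a smooth Fourier cutoff, equal to $1$ for $|\xi|\le R$ and to $0$
for $|\xi|\ge2R$. For dyadic $M$ we set $\P_M=S_M-S_{M/2}$, $\P_1=S_1$, and
$\|f\|_{\BB^r}=\sup_MM^r\|\P_Mf\|_{L^2}$. For $r\ge2$, the space
$\BB^r\cap L^\infty$ satisfies the usual tame product and composition
estimates. Splitting $f$ and $h$ at frequency $M/16$ gives, for
$\gamma\in\{\frac12,1\}$, $\mu\ge0$ and $M\ge2$,
\begin{align}
\|[\P_M,f]h\|_{L^2}&\lesssim M^{-r}\Big(\|f\|_{C^\gamma}\|h\|_{\BB^{r-\gamma}}
+\|f\|_{\BB^{r+\mu}}\sup_RR^{-\mu}\|S_Rh\|_{L^\infty}\Big),\label{P1}\\
\|\P_M(fh)-f\P_Mh-h\P_Mf\|_{L^2}&\lesssim M^{-r-\gamma}
\big(\|f\|_{C^\gamma}\|h\|_{\BB^r}+\|h\|_{C^\gamma}\|f\|_{\BB^r}\big).\label{P2}
\end{align}

A family of functions depending on $N$ is called \emph{$N$-smooth} if, for
every $\kappa>0$, we have $\|f\|_{H^k}\lesssim_{k,\kappa}N^{(1+\kappa)k}$ for
all large $k$. This class is stable under derivatives, products, sums of
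$N^C$ terms, and smooth functions of uniformly bounded members. For such $f$
we have $f=S_{N^{1+\eps}}f+O(N^{-\infty})$ in every $H^k$. Hence Bernstein's
inequalities at frequency $N$ hold with $\lessapprox$, up to errors
$O(N^{-\infty})$ which we do not write.

\subsection{Estimates for the Dirichlet--Neumann operator}
Assume $\|\eta\|_{C^{3/2+\eps}}\le K$. Write $G=G(\eta)$ and
$(V_f,B_f)=\bn\HH f|_\Gamma$. The chain rule gives
\begin{equation}\label{ident}
V_f=\nabla f-B_f\nabla\eta,\qquad
(1+|\nabla\eta|^2)B_f=Gf+\nabla\eta\cdot\nabla f,\qquad
\nabla\cdot V_f=-GB_f .
\end{equation}
For any function $q$ with $\bn q|_\Gamma=(P,Q)$, it also gives
\begin{equation}\label{trace}
(1+|\nabla\eta|^2)q_{yy}=\bD q+\nabla\eta\cdot\nabla Q-\nabla\cdot P
\quad\text{on }\Gamma .
\end{equation}
The other second derivatives on $\Gamma$ then follow from
$\nabla Q=\nabla q_y+q_{yy}\nabla\eta$ and
$\partial_iP=\partial_i\nabla q+\partial_i\eta\,\nabla q_y$.

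We use the following classical facts.

\smallskip\noindent{\bf(D1)}
$G$ is symmetric and
$\int fGf=\|\bn\HH f\|^2_{L^2(\Omega)}\sim\|f\|^2_{\dot H^{1/2}}$. The map
$\eta\mapsto G(\eta)$ commutes with translations. It is smooth from
$W^{1,\infty}$ to $\mathcal L(H^{1/2},H^{-1/2})$ and from $C^{1+\eps}$ to
$\mathcal L(C^{1+\eps},C^\eps)$, with each derivative bounded on bounded sets.
(After flattening $\Gamma$, this follows from the Lax--Milgram theorem and
from (D3).) Its derivative is \cite{La1,La2}
\begin{equation}\label{shape}
dG(\eta)[\dot\eta]f=-G(B_f\dot\eta)-\nabla\cdot(V_f\dot\eta).
\end{equation}

\smallskip\noindent{\bf(D2)}
$G:H^r\to H^{r-1}$ is bounded for $-\frac12\le r\le\frac32$. For $r=\frac32$
this is the $H^2$ regularity of the Dirichlet problem in $C^{3/2+\eps}$
domains \cite[Chapter 14]{MS}. The rest follows by duality and interpolation.

\smallskip\noindent{\bf(D3)}
Let $0<\gamma\le\frac12+\eps$, and let $q$ be bounded with
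$\bD q=\bn\cdot\mathbf f+f$. Then
\[
\|e^{-y/2}\bn q\|_{C^\gamma(\overline\Omega)}\lesssim\|q|_\Gamma\|_{C^{1+\gamma}}
+\|e^{-y/2}\mathbf f\|_{C^\gamma(\overline\Omega)}+\|e^{-y/2}f\|_{L^\infty(\Omega)} .
\]
This is Schauder's estimate \cite[Theorem 8.33]{GT}, which needs only a
$C^{1+\gamma}$ boundary, together with Fourier series in $x$ at large depth.

\smallskip\noindent{\bf(D4)}
For $\rho>0$, Dahlberg's theorem \cite{Da} and interior estimates give
\[
\|\HH f(\cdot,\eta-\rho)\|_{L^2}+\rho\|(\bn\HH f)(\cdot,\eta-\rho)\|_{L^2}
\lesssim\|f\|_{L^2}.
\]

By \eqref{ident} and $\int G\psi=0$, the potential \eqref{init} is given by
\begin{equation}\label{init2}
\beta_\infty=\frac1{(2\pi)^d}\int(\beta_0-\eta_0G\beta_0),\qquad
\Delta\psi=-G\beta_0+\nabla\cdot\big((\beta_0-\beta_\infty)\nabla\eta_0\big).
\end{equation}
Multiplication by $\nabla\eta$ is bounded on $H^{\pm1/2}$. So (D2) and
\eqref{init2} show that
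\begin{equation}\label{oblique}
B_f=\beta+\text{constant}\quad\Longrightarrow\quad
\|f\|_{\dot H^{1/2}}\lesssim\|\beta\|_{H^{-1/2}} .
\end{equation}

We need two commutator estimates. The first is a weak form of Calder\'on's.

\begin{lemma}\label{com1}
For $R\ge2$,
\[
\|[G,\chi]f\|_{L^2}\lesssim\|\chi\|_{C^{1+\eps/2}}
\big(\log R\,\|f\|_{L^2}+R^{-\frac12}\|f\|_{H^{1/2}}\big).
\]
\end{lemma}
\begin{proof}
Green's formula for $\HH\chi\,\HH f$ and $\HH\varphi$ gives
\[
\int\varphi\,[G,\chi]f=\int\varphi f\,G\chi
-2\int_\Omega\HH\varphi\;\bn\HH\chi\cdot\bn\HH f .
\]
By (D3), $|\bn\HH\chi|\lesssim e^{y/2}\|\chi\|_{C^{1+\eps/2}}$. Slice $\Omega$ by
the depth $\rho=\eta-y$ and apply (D4) to $\HH\varphi$. For $\rho>1/R$, apply
(D4) to $\bn\HH f$. For $\rho<1/R$, use Cauchy--Schwarz and (D1).
\end{proof}

\begin{lemma}\label{com2}
Let $k\ge3$ and $\|f\|_{C^{1+\eps}}\lesssim1$. Then
\[
\|[\P_M,G]f\|_{L^2}\lesssim M^{-k}\big(\|\eta\|_{\BB^{k+1}}+\|f\|_{\BB^{k+1/2}}\big).
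\]
\end{lemma}
The proof is in the appendix.

\subsection{Smooth solutions}
We take the smooth theory for granted. Smooth data give a unique maximal
smooth solution, which continues as long as a fixed high Sobolev norm of
$(\eta,\psi)$ stays bounded. For a smooth finite-dimensional family of data,
the set of parameters for which the solution exists on $[0,T]$ is open, and
the solution is smooth in the parameters. The linearized equation is solvable
in $C^\infty$, forward and backward in time. See \cite{Wu1,Wu2,La1,La2,ABZ1};
the proofs there are written on $\R^d$ and apply equally on $\T^d$.

Let $a=-p_y|_\Gamma$ be the Taylor coefficient.

\begin{lemma}\label{coef}
If a smooth solution satisfies $\|u\|_\CC\le K$, then $a\gtrsim1$ and
\[
\|e^{-y/2}v\|_{C^{1+\eps}(\overline\Omega)}+\|V\|_{C^{1+\eps}}
+\|a\|_{C^{1/2+\eps}}+\|D_ta\|_{L^\infty}\lesssim1 .
\]
\end{lemma}
\begin{proof}
By (D3), $\bn\Phi_y\in C^\eps(\overline\Omega)$. Interior estimates give
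$|\bn^3\Phi_y|\lesssim\rho^{\eps-2}$ at depth $\rho\le1$, with exponential decay
at large depth. Integrating in $y$ we get
$|\bn^3\Phi|\lesssim\rho^{\eps-1}$, which gives the bounds on $v$ and $V$.

Since $\bD p=-|\bn v|^2$, (D3) applied to $p+y$ bounds $\bn p$, hence $a$, in
$C^{1/2+\eps}$. The maximum principle gives $p\ge\HH\eta-y$. The right side is
harmonic, positive, zero on $\Gamma$, and at least $1$ at a depth depending on
$K$. Hopf's lemma in $C^{1+\eps}$ domains \cite{Wi} yields $a\gtrsim1$.

Finally, as in \cite{CL}, $q=D_tp$ vanishes on $\Gamma$, and $D_tv=-\bn(p+y)$
gives
\[
\bD q=4\,\bn\cdot(\bn v\,\bn p)+2\operatorname{tr}(\bn v)^3 .
\]
So $\bn q$ is bounded by (D3), and so is $D_ta=(v_y\cdot\bn p-q_y)|_\Gamma$.
\end{proof}

\subsection{Probability tool-box}
Besides It\^o's formula, we use the exponential inequality for a continuous
real martingale with $\mathcal M_0=0$ and quadratic variation at most $Q$:
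\begin{equation}\label{mart}
\mathbb P\big[\sup_\tau|\mathcal M_\tau|>\lambda\sqrt Q\,\big]\le2e^{-\lambda^2/2}.
\end{equation}
We also use the standard fact that, for $\frac32+\eps<s$, the truncations
$(\Pi_N\eta^\omega,\Pi_N\beta^\omega)$ with $N$ dyadic converge almost surely
in $C^{3/2+\eps}\times C^{1+\eps}$.

\section{Key iterative steps}

\subsection{The key estimates}
Fix $T\le1$, and let $N$ be dyadic and large in terms of $K$. A datum in
$E_N\times E_N$ is called \emph{admissible} if its solution exists on $[0,T]$
and satisfies $\|u(t)\|_\CC\le K$ there. Given $h\in E_N\times E_N$, we add
$\nu h$ to the datum, and denote by primes the derivatives in $\nu$ at $\nu=0$.

\begin{proposition}\label{loc}
There is $C$ such that the following holds for every admissible datum and
every $h$ with $\|h\|_{L^2}\le N$. For $|\nu|\le N^{-C}$ the solution exists on
$[0,T]$, with $\|u(t)\|_\CC\le K+1$. The functions $\eta,\psi,V,B,a$ and their
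derivatives in $\nu$ are $N$-smooth, uniformly in $t$, $\nu$, $h$ and the
datum. Their time derivatives are bounded by powers of $N$.
\end{proposition}

Let $(h_j)$ enumerate the vectors $(e_i,0)$ and $(0,N^{1/2}e_i)$ with
$\frac N2<\lambda_i\le N$. A subscript $j$ on a derivative means that $h=h_j$.

\begin{proposition}\label{key}
Let $|\gamma_j|\lesssim N^{-s-d/2}$, and set
$Z=\sum_j\gamma_j^2\eta_j''$ and $Z^B=\sum_j\gamma_j^2B_j''$. At every
admissible datum, uniformly on $[0,T]$,
\begin{align}
\sup_x\sum_j\gamma_j^2\big(|\eta_j'|^2+N^{-1}|B_j'|^2\big)&\lessapprox N^{-2s},\label{k1}\\
\|Z\|_{L^\infty}+N^{-\frac12}\|Z^B\|_{L^\infty}&\lessapprox N^{\frac32+\frac d4-2s},\label{k2}\\
\|Z\|_{L^2}+N^{-\frac12}\|Z^B\|_{L^2}&\lessapprox N^{\frac32-2s}.\label{k3}
\end{align}
\end{proposition}

\subsection{Induction step}
From now on $\eps$ is small compared with the positive numbers $s-\sigma$,
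$s-\frac32$ and $2s-3-\frac d4$.

\begin{proposition}\label{step}
Let $N$ be large and $\frac N2<n\le N$. Condition on the modes with
$\lambda_j\le\frac N2$, and assume that $u_{N/2}$ exists on $[0,T]$ with
$\|u_{N/2}(t)\|_\CC\le K-1$. Then, outside an event of conditional probability
at most $e^{-N^\eps}$, the solution $u_n$ exists on $[0,T]$ and satisfies
\eqref{incr}.
\end{proposition}
\begin{proof}
The part of the data with $\frac N2<\lambda_j\le n$ is independent of the lower
modes. It has the law of $\sum_j\gamma_jW_j(1)h_j$, with
$|\gamma_j|\lesssim N^{-s-d/2}$ and independent Brownian motions $W_j$. Let
$u^\tau$ be the solution whose datum is that of $u_{N/2}$ plus
$\sum_j\gamma_jW_j(\tau)h_j$.

Let $\mathcal O\subset E_N\times E_N$ be the open set of data whose solution
exists on $[0,T]$ with $\sup_t\|u(t)\|_\CC<K$. By Proposition \ref{loc}, the
solution is defined and smooth in the datum near $\overline{\mathcal O}$, and
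the points of $\overline{\mathcal O}$ are admissible. Let $\tau_*$ be the
minimum of $1$ and the exit time from $\mathcal O$. For $\tau\le\tau_*$, define
$\mathcal M^\tau,\mathcal M^{B,\tau}$ by
\[
\eta^\tau-\eta^0=\mathcal M^\tau+\frac12\int_0^\tau Z\,d\tau',\qquad
B^\tau-B^0=\mathcal M^{B,\tau}+\frac12\int_0^\tau Z^B\,d\tau' .
\]
For each $(t,x)$, It\^o's formula shows that $\mathcal M$ and
$N^{-1/2}\mathcal M^B$, stopped at $\tau_*$, are martingales. By \eqref{k1}
their quadratic variations are $\lessapprox N^{-2s}$. By Proposition
\ref{loc} they are Lipschitz in $(t,x)$ with constant $N^C$. Apply
\eqref{mart} with $\lambda=N^\eps$ at the points of a grid of mesh $N^{-C-s}$.
Outside an event of probability $e^{-N^\eps}$ we obtain
\[
\sup_{\tau\le\tau_*}\ \sup_{t,x}
\big(|\mathcal M^\tau|+N^{-\frac12}|\mathcal M^{B,\tau}|\big)\lessapprox N^{-s}.
\]
The difference $u^\tau-u^0$ is $N$-smooth. Bernstein's inequalities,
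\eqref{k2} and \eqref{k3} therefore give, for $\tau\le\tau_*$,
\begin{align*}
\|u^\tau-u^0\|_\CC&\lessapprox N^{\frac32}\big(N^{-s}+N^{\frac32+\frac d4-2s}\big),\\
\|u^\tau-u^0\|_{H^\sigma\times H^{\sigma-1/2}}&\lessapprox
N^\sigma\big(N^{-s}+N^{\frac32-2s}\big).
\end{align*}
By the choice of $\eps$, the sum of the two norms is at most $N^{-\eps}$. In
particular $\sup_t\|u^{\tau_*}\|_\CC<K$. So the path has not left $\mathcal O$,
we have $\tau_*=1$, and \eqref{incr} holds.
\end{proof}

\subsection{Proof of the main theorems}
Let $\delta>0$. Note that $|\beta_\infty|\le\|\beta_0\|_{L^\infty}$. We may thus
choose $K$ so that, with probability at least $1-\frac\delta2$, we have
$\|u_N(0)\|_\CC\le K-3$ for all dyadic $N$. Next choose $N_0$ so large that
Proposition \ref{step} applies for $N>N_0$, and that
\[
\sum_{N>N_0}N^{-\eps}\le1,\qquad\sum_{N>N_0}Ne^{-N^\eps}\le\frac\delta2,
\]
the sums being dyadic. This choice does not depend on $T\le1$. Finally, the
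data in $E_{N_0}\times E_{N_0}$ with $\|u(0)\|_\CC\le K-3$ form a compact set.
Hence there is $T>0$ such that their solutions exist on $[0,T]$ with
$\|u(t)\|_\CC\le K-2$.

Now apply Proposition \ref{step} successively for $N=2N_0,4N_0,\dots$ and all
$n\in(\frac N2,N]$. As long as no exceptional event has occurred, summing
\eqref{incr} gives $\|u_{N/2}\|_\CC\le K-1$, so the next step is allowed. This
proves Theorem \ref{local}.

By \eqref{incr}, $(u_n)$ is a Cauchy sequence. By \eqref{init2} and (D1),
$\nabla\psi_n$ and $G(\eta_n)\psi_n$ converge uniformly. So we may pass to the
limit in \eqref{WW}, and the limit $(\eta,\psi)$ is of class $C^1$. Negative
times follow by reversing time, since $(\eta^\omega,-\beta^\omega)$ has the
same law as $(\eta^\omega,\beta^\omega)$. We decrease $T$ to accommodate the
finitely many $n<N_0$. As $\delta$ is arbitrary, Theorem \ref{main} follows.
\qed

\section{Mapping properties of the linearized flow}\label{sec:lin}

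In this section $u$ is a smooth solution with $\|u\|_\CC\le K$ on $[0,T]$. For
$w=(\zeta,\theta)$, set
\[
\LL w=\big(\partial_t\zeta+\nabla\cdot(V\zeta)-G\theta,\ D_t\theta+a\zeta\big).
\]
The linearization of \eqref{WW} is $\LL w=0$, in terms of Alinhac's good
unknown $(\zeta,\theta)=(\eta',\psi'-B\eta')$. This is due to Lannes
\cite{La1}, and is rederived in Section \ref{sec:var}.

\subsection{Energy estimates}
Let $X=L^2\times H^{1/2}$, $X'=H^{-1/2}\times L^2$, and
\[
\EE(w)=\int(a\zeta^2+\theta G\theta+\theta^2)\sim\|w\|_X^2 .
\]

\begin{lemma}\label{energy}
If $\LL w=(f_1,f_2)$, then
\begin{equation}\label{en}
\frac12\frac d{dt}\EE(w)=\int\big(a\zeta f_1+(G\theta+\theta)f_2\big)+O(\EE(w)).
\end{equation}
If moreover $\LL w^*=0$, then
\begin{equation}\label{sym}
\frac d{dt}\int(\zeta\theta^*-\theta\zeta^*)=\int(f_1\theta^*-f_2\zeta^*).
\end{equation}
The flow of $\LL w=0$ is bounded on $X$ and on $X'$, forward and backward in
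time.
\end{lemma}
\begin{proof}
Let $\Theta=\HH\theta$. Since $v$ is divergence free and transports $\Omega$,
\[
\frac12\frac d{dt}\int_\Omega|\bn\Theta|^2
=\int G\theta\,D_t\theta-\int_\Omega\bn\Theta\cdot(\bn v\,\bn\Theta).
\]
By Lemma \ref{coef} the last term is $O(\EE)$, and
$\frac12\frac d{dt}\int a\zeta^2=\int a\zeta(G\theta+f_1)+O(\EE)$. The terms
$a\zeta G\theta$ cancel. Adding the derivative of $\frac12\int\theta^2$ gives
\eqref{en}, and the bound on $X$ follows. Identity \eqref{sym} comes from
integration by parts and the symmetry of $G$. The bilinear form in \eqref{sym}
is a duality between $X'$ and $X$, and it is conserved by the flow. This gives
the bound on $X'$.
\end{proof}

\subsection{The almost transport estimate}
The following $L^\infty$ bound is what takes us below the scaling exponent.

\begin{proposition}\label{transport}
Let $R\ge2$, and let $\LL w=(\nabla\cdot F,f_2)$ with $\zeta(0)=0$. Assume that
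on $[0,T]\times\T^d$
\[
R^{\frac12}|F|+R^{-\frac12}|\nabla F|+|f_2|+|\theta(0)|\le A .
\]
Then
$\|S_R\zeta\|_{L^\infty}+R^{1/2}\|S_R\theta\|_{L^\infty}
\lesssim R^{\frac12+\frac d4}(\log R)^3A$ on $[0,T]$.
\end{proposition}
\begin{proof}
Fix $(t_0,x_0)$, and let $k_R$ be the kernel of $S_R$ centered at $x_0$. Solve
$\LL w^*=0$ backward in time from
\[
w^*(t_0)=(0,R^{-\frac d2}k_R)\qquad\text{or}\qquad
w^*(t_0)=(R^{\frac12-\frac d2}k_R,0).
\]
In both cases Lemma \ref{energy} gives, on $[0,t_0]$,
\begin{equation}\label{dual}
\|w^*\|_X\lesssim R^{\frac12},\qquad\|w^*\|_{X'}\lesssim\log R .
\end{equation}

\smallskip\noindent$\bullet$ {\bf Step 1: $w^*$ stays near a particle path.}
Let $\chi_1,\dots,\chi_{2d}$ solve $D_t\chi_i=0$. At time $t_0$ we take them
equal to the sines, and to one minus the cosines, of the coordinates of
$x-x_0$. Since $V\in C^{1+\eps}$, they are bounded in $C^{1+\eps}$. Moreover
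$(\sum_{i\ge1}\chi_i^2)^{1/2}\sim\ell$, where $\ell(t,x)$ is the distance from
$x$ to the trajectory of $V$ through $(t_0,x_0)$. We have
\[
\LL(\chi_iw^*)=(-[G,\chi_i]\theta^*,0),\qquad\|\chi_iw^*(t_0)\|_X\lesssim1 .
\]
By Lemma \ref{com1} and \eqref{dual}, the source is $O((\log R)^2)$ in $L^2$.
Let $\chi_0$ be the constant $R^{-1/2}$. From \eqref{en} and \eqref{dual} we get
\begin{equation}\label{virial}
\|\chi_iw^*\|_X\lesssim(\log R)^2,\qquad0\le i\le2d .
\end{equation}

\smallskip\noindent$\bullet$ {\bf Step 2: pairing with the source.}
Set $m_i=\chi_i/\sum_{l=0}^{2d}\chi_l^2$, so that $\sum_im_i\chi_i=1$. Then
\[
|m_i|+R^{-\frac12}|\nabla m_i|\lesssim m:=(R^{-\frac12}+\ell)^{-1},\qquad
\|m\|_{L^2}\lesssim R^{\frac12-\frac d4}\log R .
\]
The assumptions give $\|m_iF\|_{L^2}\lesssim R^{-1/2}A\|m\|_{L^2}$ and
$\|m_iF\|_{H^1}\lesssim R^{1/2}A\|m\|_{L^2}$. Writing
$m_i\nabla\cdot F=\nabla\cdot(m_iF)-\nabla m_i\cdot F$ and interpolating, we
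obtain
\[
\|m_i\nabla\cdot F\|_{H^{-1/2}}+\|m_if_2\|_{L^2}+\|m_i(0)\theta(0)\|_{L^2}
\lesssim R^{\frac12-\frac d4}(\log R)A .
\]
Integrate \eqref{sym} over $[0,t_0]$, insert $\sum_im_i\chi_i=1$ in each term,
and use \eqref{virial}. This gives
\[
\Big|\int(\zeta\theta^*-\theta\zeta^*)(t_0)\Big|
\lesssim R^{\frac12-\frac d4}(\log R)^3A .
\]
For our two choices of $w^*$, the left side equals
$R^{-d/2}|S_R\zeta(t_0,x_0)|$ and $R^{1/2-d/2}|S_R\theta(t_0,x_0)|$.
\end{proof}

\section{Frequency localization}

We now prove Proposition \ref{loc}.

\subsection{Propagation of high regularity}
The next lemma is in the spirit of the continuation criteria of
\cite{dP,IPTT}, and it uses the unknowns of \cite{ABZ1}. We need a bound that
is linear in the high norm, so we give the proof.

\begin{lemma}\label{tame}
Let $k\ge3$ and $\NN=1+\|\eta\|_{\BB^{k+1}}+\|B\|_{\BB^{k+1/2}}$. If
$\|u\|_\CC\le K$ on $[0,T]$, then for $t\in[0,T]$
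\[
\NN(t)+\|V(t)\|_{\BB^{k+1/2}}+\|a(t)\|_{\BB^k}\lesssim\NN(0).
\]
\end{lemma}
\begin{proof}
Let $M\ge2$. We write $O_r$ for a function whose $L^2$ norm is
$\lesssim\NN M^{-r}$.

\smallskip\noindent$\bullet$ {\bf Step 1: $V$ and $a$.}
Lemma \ref{com2} and (D2) give $\|GB\|_{\BB^{k-1/2}}\lesssim\NN$. By
\eqref{ident}, $\nabla\cdot V=-GB$ and
$\partial_iV_j-\partial_jV_i=\partial_jB\,\partial_i\eta-\partial_iB\,\partial_j\eta$.
Hence $\|V\|_{\BB^{k+1/2}}\lesssim\NN$, and then
$\|GV\|_{\BB^{k-1/2}}\lesssim\NN$.

The function $p+y+\frac12|v|^2$ is bounded and harmonic. Taking its normal
derivative, we find
\[
(1+|\nabla\eta|^2)a=1-G\eta+\sum_f\big(fGf-\tfrac12G(f^2)\big),
\]
where $f$ runs over the components of $(V,B)$. By Lemma \ref{com2} and (D2),
$\P_MG\eta=O_k$. By Lemma \ref{com2} and \eqref{P1},
\[
\P_M\big(fGf-\tfrac12G(f^2)\big)=(S_Mf)\,G\P_Mf-\tfrac12G\P_M(f^2)+O_k .
\]
By \eqref{P2}, $\frac12\P_M(f^2)-(S_Mf)\P_Mf$ is $O_{k+3/2}$. Its spectrum lies
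in $|\xi|\le4M$, so its image under $G$ is $O_{k+1/2}$. The remaining term
$[G,S_Mf]\P_Mf$ is $O_k$ by Lemma \ref{com1} with $R=M$. Thus
$\|a\|_{\BB^k}\lesssim\NN$.

\smallskip\noindent$\bullet$ {\bf Step 2: the dyadic equations.}
Fix $i$ and set $\varrho=\partial_i\eta$. By translation invariance,
$\LL(\varrho,V_i)=0$. Together with \eqref{ident} and the vertical Euler
equation, this reads
\[
D_t\varrho=GV_i+\varrho\,GB,\qquad D_tV_i=-a\varrho,\qquad D_tB=a-1 .
\]
Define $\zeta^M_i=\P_M\varrho$ and $\theta^M_i=\P_MV_i+(S_M\varrho)\P_MB$. We
claim that
\begin{equation}\label{dyadic}
\LL(\zeta_i^M,\theta_i^M)=(O_k,O_{k+1/2}).
\end{equation}

For the first component, \eqref{P1} with $(\gamma,\mu)=(1,\frac12)$ gives
$[D_t,\P_M]\varrho=O_k$. With $(\gamma,\mu)=(\frac12,0)$ it gives
$[\P_M,\varrho]GB=O_k$. Lemma \ref{com2} lets us commute $\P_M$ with $G$ up to
$O_k$. Since $|\varrho-S_M\varrho|\lesssim M^{-1/2}$, we arrive at
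\[
D_t\zeta_i^M=G\P_MV_i+(S_M\varrho)\,G\P_MB+O_k .
\]
As $\|S_M\varrho\|_{C^{1+\eps/2}}\lesssim M^{(1-\eps)/2}$, Lemma \ref{com1}
shows that the right side is $G\theta_i^M+O_k$. Also
$\zeta_i^M\nabla\cdot V=O_k$.

For the second component, \eqref{P1} with $(\gamma,\mu)=(1,0)$ gives
$[D_t,\P_M](V,B)=O_{k+1/2}$. The function
$D_tS_M\varrho=S_MD_t\varrho+[V\cdot\nabla,S_M]\varrho$ is bounded. Therefore
\[
D_t\theta_i^M=-\P_M(a\varrho)+(S_M\varrho)\P_Ma+O_{k+1/2}
=-a\zeta_i^M+O_{k+1/2},
\]
by \eqref{P2} with $\gamma=\frac12$. This proves \eqref{dyadic}.

Let $\EE_M=\sum_i\EE(\zeta_i^M,\theta_i^M)$. The spectrum of $\theta_i^M$ lies
in $|\xi|\le4M$, so (D2) gives
$\|G\theta_i^M\|_{L^2}\lesssim M^{1/2}\EE_M^{1/2}$. By \eqref{en},
\begin{equation}\label{EM}
M^k\EE_M(t)^{\frac12}\lesssim\NN(0)+\int_0^t\NN(t')\,dt' .
\end{equation}

\smallskip\noindent$\bullet$ {\bf Step 3: coercivity.}
Let $b=\P_MB$ and $\theta^M=(\theta^M_i)_i$. By \eqref{ident} and Lemma
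\ref{com2},
\[
\nabla\cdot\theta^M=-Gb+\nabla\cdot(b\,S_M\nabla\eta)+O_k .
\]
Multiply by $b$ and integrate. The middle term gives
$\frac12\int b^2S_M\Delta\eta$, which is
$O(M^{1/2}\|b\|_{L^2}^2)=O(\NN M^{-k}\|b\|_{L^2})$. Since
$\int bGb\gtrsim M\|b\|_{L^2}^2$, we obtain
\[
M^{k+\frac12}\|\P_MB\|_{L^2}\lesssim M^k\EE_M^{\frac12}+M^{-\frac12}\NN .
\]
Clearly $M^{k+1}\|\P_M\eta\|_{L^2}\lesssim M^k\EE_M^{1/2}$. For large $M$ the
term $M^{-1/2}\NN$ can be absorbed, and bounded $M$ are controlled by $K$.
Hence $\NN\lesssim1+\sup_MM^k\EE_M^{1/2}$. We conclude with \eqref{EM} and
Gronwall's lemma.
\end{proof}

\subsection{Proof of Proposition \ref{loc}}
Here $C$ denotes exponents independent of $N$, which may depend on the number
of derivatives. For data in $E_N\times E_N$ we have $\NN(0)\lesssim N^{k+1}$.
So, as long as $\|u\|_\CC\le K+1$, Lemma \ref{tame} shows that $\eta,V,B,a$
are $N$-smooth. So is $\psi$, because $\nabla\psi=V+B\nabla\eta$ and its mean
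is bounded by \eqref{WW}. In particular the solution can be continued.

Write \eqref{WW} as $\partial_tU=\mathcal F(U)$, with $U=(\eta,\psi)$. By (D1),
translation invariance and the chain rule, for bounded
$\|\nabla\eta\|_{L^\infty}$ we have
\begin{equation}\label{crude}
\|d^j\mathcal F(U)[U_1,\dots,U_j]\|_{H^k}\lesssim
(1+\|U\|_{H^{k+5}})^C\prod_l\|U_l\|_{H^{k+5}} .
\end{equation}
Similar polynomial bounds hold for $V,B,a$ as functions of $U$, and for the
initial data \eqref{init2}.

As long as $\|u\|_\CC\le K+1$, Lemma \ref{energy} gives
$\|\partial_\nu U\|_{L^2}\le N^C$. Interpolating with the high Sobolev bounds,
we find that $u$ moves by at most $N^C|\nu|^{1/2}$ in $\|\cdot\|_\CC$. By
continuity in $\nu$, the solution exists with $\|u\|_\CC\le K+1$ on an interval
$I=[-N^{-C},N^{-C}]$.

We use Landau's inequality on $I$, with suprema over $t$ and $\nu$:
\begin{equation}\label{landau}
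\sup\|\P_M\partial_\nu f\|_{L^2}\le N^C\big(\sup\|\P_Mf\|_{L^2}\big)^{\frac12}
\big(\sup\|f\|_{L^2}+\sup\|\partial_\nu^2f\|_{L^2}\big)^{\frac12}.
\end{equation}
Let $\mu_j=1+\sup\|\partial_\nu^jU\|_{L^2}$, which is finite. Let $j\ge2$.
Assume that $\mu_{j-1}\le N^C$, and that the derivatives of order at most
$j-2$ are bounded by powers of $N$ in every $H^k$. This is true for $j=2$.
By \eqref{landau},
\[
\|\partial_\nu^{j-1}U\|_{H^k}\le N^C\mu_j^{1/2}\quad\text{for every }k .
\]
Interpolating between $L^2$ and $H^{12}$ gives
$\|\partial_\nu^{j-1}U\|_{H^6}\le N^C\mu_j^{1/4}$. Now $\partial_\nu^jU$ solves
the linearized equation with a source made of lower derivatives, at most
quadratic in $\partial_\nu^{j-1}U$. By \eqref{crude} and \eqref{en},
$\mu_j\le N^C\mu_j^{1/2}$. Thus $\mu_j\le N^C$, and the induction continues.

So all $\nu$-derivatives of $\eta,\psi,V,B,a$ are bounded by powers of $N$ in
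every $H^k$. By the equation, the same holds for their time derivatives.
Finally, \eqref{landau} shows that if $f$ is $N$-smooth and
$\|\partial_\nu^2f\|_{L^2}\le N^C$, then $\partial_\nu f$ is $N$-smooth. We
apply this repeatedly. \qed

\section{$L^\infty$ bounds for the first and second variations}\label{sec:var}

In this section we prove Proposition \ref{key}.

\subsection{The equations}
We differentiate $\Phi$ and $p$ in $\nu$ at fixed $(t,x,y)$. Set
\[
\zeta=\eta',\quad\Theta=\Phi',\quad\theta=\Theta|_\Gamma,\qquad
\wt\zeta=\eta'',\quad\wt\Theta=\Phi'',\quad\wt\theta=\wt\Theta|_\Gamma .
\]
The functions $\Theta,\wt\Theta$ are bounded and harmonic. The boundary
conditions are
\[
\partial_t\eta+\nabla\cdot\int_{-\infty}^\eta\nabla\Phi\,dy=0,\qquad
p(t,x,\eta)=0 .
\]
Also $p'=-D_t\Theta$ and $p''=-D_t\wt\Theta-|\bn\Theta|^2$. Differentiating the
boundary conditions once gives $\LL(\zeta,\theta)=0$ and $p'|_\Gamma=a\zeta$.
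Differentiating them twice gives
\begin{equation}\label{second}
\LL(\wt\zeta,\wt\theta)=\Big(-\nabla\cdot\big(2\zeta\nabla\Theta+\zeta^2\nabla\Phi_y\big),\
-|\bn\Theta|^2+2\zeta p_y'+\zeta^2p_{yy}\Big).
\end{equation}
Here and below, functions on $\Omega$ are first differentiated and then
restricted to $\Gamma$. The chain rule also gives
\begin{gather}
\psi'=\theta+B\zeta,\qquad(V',B')=\bn\Theta+\zeta\bn\Phi_y,\label{v1}\\
\psi''=\wt\theta+B\wt\zeta+2\zeta\Theta_y+\zeta^2\Phi_{yy},\qquad
B''=\wt\Theta_y+\wt\zeta\Phi_{yy}+2\zeta\Theta_{yy}+\zeta^2\Phi_{yyy}.\label{v2}
\end{gather}

By Lemma \ref{coef}, Proposition \ref{loc} and \eqref{trace}, the traces of
$\bn^2\Phi$ and of $\bn p=a(\nabla\eta,-1)$ are bounded and $N$-smooth. Using
\eqref{trace} again, we get on $\Gamma$
\begin{equation}\label{back}
|\nabla(\bn^2\Phi|_\Gamma)|+|\bn^3\Phi|+|p_{yy}|\lessapprox N .
\end{equation}
By \eqref{v1} and \eqref{v2}, $\theta$, $\bn\Theta|_\Gamma$ and $\wt\theta$ are
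$N$-smooth as well.

\subsection{The first variation}
Let $h=(h^\eta,h^\beta)=\sum_j\alpha_jh_j$ with $\sum_j\alpha_j^2\le1$. Then
$\|h^\eta\|_{L^2}+\|h^\beta\|_{H^{-1/2}}\lesssim1$. At $t=0$, \eqref{v1} shows
that $\Theta_y=h^\beta-h^\eta\Phi_{yy}+\text{constant}$ on $\Gamma$, and that
the mean of $\theta$ is $O(1)$. By \eqref{oblique} and Lemma \ref{energy},
$\|(\zeta,\theta)\|_X\lesssim1$ on $[0,T]$. Bernstein's inequalities and (D3)
give
\[
\|\zeta\|_{L^\infty}\lessapprox N^{\frac d2},\qquad
\|e^{-y/2}\bn\Theta\|_{C^\eps(\overline\Omega)}\lesssim\|\theta\|_{C^{1+\eps}}
\lessapprox N^{\frac12+\frac d2}.
\]
The variation of the pressure solves
$\bD p'=-2\bn\cdot(\bn^2\Phi\,\bn\Theta)$ with $p'|_\Gamma=a\zeta$. So (D3) gives
$|p_y'|\lessapprox N^{1+d/2}$. Using also \eqref{trace} and \eqref{v1}, we
obtain on $\Gamma$
\begin{equation}\label{first}
|\zeta|+\frac{|\bn\Theta|+|B'|}{N^{1/2}}+\frac{|\nabla\zeta|+|p_y'|}{N}
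+\frac{|\nabla(\bn\Theta|_\Gamma)|+|\Theta_{yy}|}{N^{3/2}}\lessapprox N^{\frac d2}.
\end{equation}

Fix $(t,x)$. Each quantity in \eqref{first} is a linear functional $l(h)$, and
\[
\Big(\sum_j|l(h_j)|^2\Big)^{\frac12}
=\sup_{\sum\alpha_j^2\le1}\Big|l\Big(\sum_j\alpha_jh_j\Big)\Big| .
\]
This is where the Sobolev loss disappears. As
$|\gamma_j|\lesssim N^{-s-d/2}$, we conclude:
\begin{equation}\label{square}
\begin{gathered}
\text{\eqref{first} holds with the right side $N^{-s}$,}\\
\text{if each $|l|$ is replaced by }\Big(\sum_j\gamma_j^2|l(h_j)|^2\Big)^{\frac12}.
\end{gathered}
\end{equation}
In particular \eqref{k1} holds.

\subsection{The second variation}
Recall that $Z=\sum_j\gamma_j^2\wt\zeta_j$, and set
$Y=\sum_j\gamma_j^2\wt\theta_j$. Both are $N$-smooth. Summing \eqref{second}
gives $\LL(Z,Y)=(\nabla\cdot F,f_2)$. By Cauchy--Schwarz in $j$, \eqref{square}
and \eqref{back},
\begin{equation}\label{source}
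N^{\frac12}|F|+N^{-\frac12}|\nabla F|+|f_2|\lessapprox N^{1-2s}.
\end{equation}

Next we consider the initial value. Clearly $Z(0)=0$. If $h_j=(0,N^{1/2}e_i)$,
then $\wt\theta_j(0)=0$, since \eqref{init} is linear in $\beta_0$. Let
$h_j=(e_i,0)$. At $t=0$, both $B'$ and $B''$ are constants. By \eqref{v1},
\[
\Theta_y=-e_i\Phi_{yy}+\text{constant}\quad\text{on }\Gamma .
\]
Since $\Theta_y\to0$ as $y\to-\infty$, the maximum principle gives
$|\Theta_y|\lesssim1$. By (D3), $|\Theta_{yy}|\lessapprox N$. In the same way,
\eqref{v2} and \eqref{back} give $|\wt\Theta_y|\lessapprox Ne^{y/2}$ in
$\Omega$. Integrating in $y$, we see that the oscillation of $\wt\theta_j(0)$
is $\lessapprox N$. Its mean is $O(1)$ by \eqref{v2}, because $\psi''$ has mean
zero. As $\sum_j\gamma_j^2\lesssim N^{-2s}$, we obtain
\begin{equation}\label{Y0}
\|Y(0)\|_{L^\infty}\lessapprox N^{1-2s}.
\end{equation}

Proposition \ref{transport} with $R=N^{1+\eps}$, together with \eqref{source}
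and \eqref{Y0}, now yields
\begin{equation}\label{ZY}
\|Z\|_{L^\infty}+N^{\frac12}\|Y\|_{L^\infty}\lessapprox N^{\frac32+\frac d4-2s}.
\end{equation}
We also have $\|GY\|_{L^2}\lessapprox N^{1/2}\|Y\|_{H^{1/2}}$. So \eqref{en},
\eqref{source} and \eqref{Y0} give
\begin{equation}\label{ZY2}
\|(Z,Y)\|_X\lessapprox N^{\frac32-2s}.
\end{equation}

Finally, \eqref{v2}, \eqref{square} and \eqref{back} show that
\[
|Z^B-B_Y-Z\Phi_{yy}|\lessapprox N^{\frac32-2s},\qquad
B_Y=\partial_y\HH Y|_\Gamma .
\]
By (D3), $\|B_Y\|_{L^\infty}\lessapprox N\|Y\|_{L^\infty}$. By \eqref{ident} and
(D2), $\|B_Y\|_{L^2}\lessapprox N^{1/2}\|Y\|_{H^{1/2}}$. Thus \eqref{ZY} gives
\eqref{k2} and \eqref{ZY2} gives \eqref{k3}. This completes the proof of
Proposition \ref{key}. \qed

\section*{Appendix: Proof of Lemma \ref{com2}}

We use Meyer's telescoping argument \cite{Me}. Set
$\NN=\|\eta\|_{\BB^{k+1}}+\|f\|_{\BB^{k+1/2}}$ and $G_R=G(S_R\eta)$. Let
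$J_R=(G_R-G_{R/2})S_{R/2}f$ for dyadic $R\ge2$, and $J_1=0$. Then
$Gf=\sum_R(G_R\P_Rf+J_R)$, so that
\[
[\P_M,G]f=\sum_R\P_MJ_R+\sum_R[\P_M,G_R]\P_Rf+\sum_{R\sim M}(G_R-G)\P_M\P_Rf
=:\mathrm I+\mathrm{II}+\mathrm{III}.
\]

Say that $w$ has \emph{size $A$ at scale $R$} in a space $E$ if
$\|\partial^\alpha w\|_E\lesssim_\alpha AR^{|\alpha|}$ for all $\alpha$. Suppose
that, at scale $R$, the functions $\eta_1,\eta_2$ have size $1$ in
$W^{1,\infty}$, their difference has size $A'$ in $W^{1,\infty}$, and $w$ has
size $A$ in $H^{1/2}$. By (D1), translation invariance and the chain rule,
$G(\eta_1)w$ has size $A$ in $H^{-1/2}$, and $(G(\eta_1)-G(\eta_2))w$ has size
$AA'$ in $H^{-1/2}$. Note also that a function of size $A$ in $H^{-1/2}$ has
$H^j$ norm $\lesssim AR^{j+1/2}$ for every $j\ge0$.

\smallskip\noindent$\bullet$ {\bf The term I.}
Apply \eqref{shape} along the segment from $S_{R/2}\eta$ to $S_R\eta$. By the
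H\"older part of (D1), the coefficients $V_{S_{R/2}f}$ and $B_{S_{R/2}f}$ have
size $1$ at scale $R$ in $L^\infty$. Their products with $\P_R\eta$ thus have
size $R^{1/2}\|\P_R\eta\|_{L^2}\le\NN R^{-k-1/2}$ in $H^{1/2}$. Hence
$\|J_R\|_{H^j}\lesssim\NN R^{j-k}$. Take $j=0$ for $R\ge M$ and $j=k+1$ for
$R<M$. This gives $\|\mathrm I\|_{L^2}\lesssim\NN M^{-k}$.

\smallskip\noindent$\bullet$ {\bf The term II.}
Let $\phi_M$ be the convolution kernel of $\P_M$ on $\R^d$, and let $\tau_z$ be
the translation by $z$. Then
\[
[\P_M,G_R]\P_Rf=\int\phi_M(z)\big(G(\tau_zS_R\eta)-G(S_R\eta)\big)\tau_z\P_Rf\,dz .
\]
The function $\tau_zS_R\eta-S_R\eta$ has size $|z|R^{1/2}$ in $W^{1,\infty}$,
and $\P_Rf$ has size $\NN R^{-k}$ in $H^{1/2}$. So the $H^j$ norm of the
commutator is $\lesssim\NN M^{-1}R^{j+1-k}$. For $R>M/4$ we take $j=0$. For
$R\le M/4$ the commutator equals $\P_MG_R\P_Rf$, which has frequency $\sim M$,
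and we take $j=k$. Summing, $\|\mathrm{II}\|_{L^2}\lesssim\NN M^{-k}$.

\smallskip\noindent$\bullet$ {\bf The term III.}
Write $G-G_R=\sum_{R'>R}(G_{R'}-G_{R'/2})$. At scale $R'$, the function
$\P_{R'}\eta$ has size $R'^{-1/2-\eps}$ in $W^{1,\infty}$, and $\P_M\P_Rf$ has
size $\NN M^{-k}$ in $H^{1/2}$. Each term is therefore
$O(R'^{-\eps}\NN M^{-k})$ in $L^2$, and the sum over $R'$ converges. \qed

\end{document}
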